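# Rationality of Genuine, Discrete-at-Infinity Automorphic Representations on Metaplectic Covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a covering group is nonlinear at infinity, its genuine automorphic forms are not cohomological, so the usual proof that Hecke eigenvalues are algebraic does not apply. We prove algebraicity for the metaplectic double covers of all simply connected semisimple groups, at every level, when the component at infinity is a discrete series satisfying a mild regularity condition. We also show that Galois conjugates over an explicit field are again automorphic. For $G_2$, $F_4$ and $E_8$ over $\mathbb Q$, the traces of rational Hecke operators are rational numbers. This applies in particular to quaternionic modular forms of half-integral weight.

The proof uses a trace formula whose terms involve square roots with uncontrolled signs. We apply it only to test functions on which a decomposition group acts in an evident way, and then vary the prime.

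## 1. Introduction

### 1.1. Context

This paper determines fields of rationality for automorphic representations of nonlinear groups. Let $G$ be a simply connected semisimple group over $\mathbb Q$ and $\tilde G(\mathbb A)$ a Brylinski–Deligne double cover of $G(\mathbb A)$. Let $\delta$ be a genuine discrete series representation of $\tilde G(\mathbb R)$ with Harish-Chandra parameter $\lambda$. We assume throughout that

$$\langle\lambda,\alpha^\vee\rangle>1\quad\text{for every non-compact simple root }\alpha\text{ of the chamber of }\lambda. \tag{$*$}$$

Let $k$ be the smallest Galois extension of $\mathbb Q$ over which $G$ is an inner form of a split group. Theorem 5.3.1 shows that rational Hecke operators on the forms of type $\delta$ have traces in $k^{\mathrm{ab}}$. For every $\delta\otimes\pi_f$ in the discrete spectrum, we deduce the following.

- The representation $\pi_f$ is defined over a finite extension of $k^{\mathrm{ab}}$, and the squares of its unramified Hecke eigenvalues generate a number field.
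- For every $\sigma\in\mathrm{Aut}(\mathbb C/k^{\mathrm{ab}})$, the representation $\delta\otimes{}^\sigma\pi_f$ occurs in the discrete spectrum with the same multiplicity.
- If $G$ is absolutely simple of type $G_2$, $F_4$ or $E_8$, then $k^{\mathrm{ab}}$ can be replaced by $\mathbb Q$, and the eigenvalues themselves generate a number field.

No condition is imposed at any finite place. Groups over totally real fields are included by restriction of scalars.

For linear groups, results of this kind come from Betti or coherent cohomology [Clo90, BHR94]. Betti cohomology still works for covers that split at infinity, which were studied by Hill and Loeffler [HL12]. As they point out, the remaining covers have no genuine forms of cohomological type.

The known nonlinear cases use extra structure. Holomorphic forms of half-integral weight can be treated algebraically [Shi73, Shi00]. Forms on $\mathrm{Mp}_{2n}$ can be compared with forms on orthogonal groups, by the theta correspondence [GI18] or by endoscopy [Li24]. Neither tool is available for a general cover. For instance, Leslie and Pollack [LP22] define modular forms of half-integral weight on exceptional groups. To our knowledge, a general cuspidal eigenform of this kind was not known to have algebraic eigenvalues, even on $G_2$.

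For linear groups, $(*)$ is the criterion for a pseudocoefficient to isolate $\delta$ in the unitary dual. This is [Dal21, prop. 2.2.1], where the argument is credited to Vogan. We need a quantitative version for non-integral $\lambda$, and obtain it from Parthasarathy's inequality, in the spirit of [HP74].

Our trace formula is an analog of Arthur's $L^2$-Lefschetz formula [Art89]; see [Ste94] for an index-theoretic approach to such formulas. The invariant trace formula for covers in [Li14] is stated under an archimedean Paley–Wiener hypothesis, so we prove the case we need directly.

We do not treat the discrete series that fail $(*)$. Their contribution to the trace formula could be cancelled by non-tempered representations, and algebraicity for them remains open in general. If $G$ is absolutely simple and simply laced and $\tilde G(\mathbb R)$ is nonlinear, the pairings in $(*)$ lie in $\frac12+\mathbb Z$, so only the value $\frac12$ is excluded.

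### 1.2. Summary

Section 2 proves a spectral gap and uses it to build test functions at infinity. Section 3 inserts them into a truncated kernel. This gives a finite formula, theorem 3.3.1, for the trace of any Hecke operator with regular support.

Section 4 works at an auxiliary prime $r$ where $G$ splits. It shows that operators supported on split regular elements determine the multiplicities of spherical representations, up to conjugation by the adjoint group.

Section 5 computes the action of a decomposition group at $r$ on the traces of these operators. A global symmetry removes the ambiguity coming from the adjoint group, and Chebotarev's theorem finishes the proof. Section 6 gives the consequences.

### 1.3. Notation

*Groups*

- $Z$ is the center of $G$, and $G_{\mathrm{ad}}=G/Z$.
- $X$ and $Y$ are the character and cocharacter lattices of a maximal torus of $G$. The Weyl group is $W$, and $Y_{\mathrm{ad}}\supseteq Y$ is the coweight lattice.
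- $K_\infty$ is a maximal compact subgroup of the connected group $G(\mathbb R)$, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$.
- Haar measures on totally disconnected groups give compact open subgroups rational volume.

*Covers* (see [BD01, §§4, 10])

- $Q:Y\to\mathbb Z$ is a Weyl- and Galois-invariant quadratic form, with bilinear form $B$. Such forms classify central extensions of $G$ by $\mathbf K_2$.
- For $y\in Y_{\mathrm{ad}}$, put $b_y=B(y,\cdot)$. Then $b_y(\alpha^\vee)=Q(\alpha^\vee)\langle\alpha,y\rangle$, so $b_y\in X$.
- $\tilde G(\mathbb A)$ is the double cover obtained from $Q$ and the quadratic Hilbert symbols. Tildes denote preimages.
- $G(\mathbb Q)$ and unipotent subgroups are identified with their canonical lifts.
- $G_{\mathrm{ad}}$ acts on the $\mathbf K_2$-extension. Hence $G_{\mathrm{ad}}(\mathbb A)$ acts on $\tilde G(\mathbb A)$, and $G_{\mathrm{ad}}(\mathbb Q)$ preserves $G(\mathbb Q)$.
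- We write $f^g=f\circ\mathrm{Ad}(g)$ and $\pi^g=\pi\circ\mathrm{Ad}(g)^{-1}$, so that $\pi^g(f)=\pi(f^g)$.

*Automorphic forms*

- A function or representation is *genuine* if the kernel $\{\pm1\}$ of the cover acts by the sign character. All test functions are genuine. Products of two genuine objects are integrated over the linear group.
- $\mathcal S_\delta$ is the space of $\tilde G(\mathbb A_f)$-smooth vectors in $\mathrm{Hom}_{\tilde G(\mathbb R)}(\delta,L^2(G(\mathbb Q)\backslash\tilde G(\mathbb A)))$. It is unitary. It is admissible by Harish-Chandra's finiteness theorem (see [MW95] for automorphic forms on covers).
- $\overline{\mathbb Q}$ is taken inside $\mathbb C$, and ${}^\sigma\pi=\pi\otimes_{\mathbb C,\sigma}\mathbb C$.

## 2. Genuine Discrete Series

### 2.1. Parameters and Characters

Fix a compact Cartan subgroup and the positive roots that make $\lambda$ dominant. Let $\rho=\rho_c+\rho_n$ be their half-sum, split into compact and non-compact parts. The lowest $\tilde K_\infty$-type $\tau_\Lambda$ of $\delta$ has multiplicity one and highest weight $\Lambda=\lambda+\rho_n-\rho_c$.

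**Lemma 2.1.1.** *We have $2\lambda\in X$, and there is $\mu\in Y_{\mathrm{ad}}$ with $2\lambda\equiv b_\mu \pmod{2X}$.*

*Proof.* The weight $\Lambda$ lives on a double cover of the compact torus, and $\Lambda-\lambda=\rho-2\rho_c\in X$. So $2\lambda\in X$.

Define $\mu$ by $\langle\alpha,\mu\rangle=\langle2\lambda,\alpha^\vee\rangle$ for simple $\alpha$. We check the congruence on each simple coroot. It is clear when $Q(\alpha^\vee)$ is odd. When $Q(\alpha^\vee)$ is even, the pullback of the $\mathbf K_2$-extension to the real form of $\mathrm{SL}_2$ attached to $\alpha$ is twice another extension. The double cover therefore splits there, so $\langle\lambda,\alpha^\vee\rangle\in\mathbb Z$ and both sides are even. ∎

We use Harish-Chandra's formula for the character $\Theta_\delta$ on an arbitrary Cartan subgroup only in the following form. It holds for semisimple groups with finite center, and the coefficients are the discrete series constants [HC65, Her83].

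**Theorem 2.1.2** (Harish-Chandra). *Let $\tilde\gamma$ lie over a regular semisimple $\gamma\in G(\mathbb R)$. Identify $X$ with the characters of the centralizer of $\gamma$ by conjugation over $\mathbb C$. Then*

$$\Theta_\delta(\tilde\gamma)\prod_{\alpha>0}(1-\alpha(\gamma)^{-1})$$

*is an integral linear combination of square roots of the numbers $(2w\lambda-2\rho)(\gamma)$, for $w\in W$.*

### 2.2. A Spectral Gap

Let $\mathbb S$ be the graded spin module of $\mathfrak p$. Its weights are $\rho_n-\sum_{\beta\in C}\beta$, where $C$ runs over sets of non-compact positive roots. Let $E$ be the irreducible $\mathfrak k$-module of highest weight $\lambda-\rho_c$.

Then $V=E\otimes\mathbb S^*$ is a genuine representation of $\tilde K_\infty$ that contains $\tau_\Lambda$ exactly once. Label the grading $V=V^+\oplus V^-$ so that $\tau_\Lambda\subseteq V^+$.

Let $\Omega$ be the Casimir element and put $\Box=|\lambda|^2-|\rho|^2-\Omega$. For a unitary representation $H$, the Dirac operator on $\mathrm{Hom}_{\tilde K_\infty}(V,H)$ is odd and self-adjoint, and its square is $\Box$ [Par72].

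**Proposition 2.2.1.** *There is $\epsilon>0$ such that, for every genuine unitary representation $H$, the spectrum of $\Box$ on $\mathrm{Hom}_{\tilde K_\infty}(V,H)$ lies in $\{0\}\cup[\epsilon,\infty)$. The kernel lies in the even part and equals $\mathrm{Hom}_{\tilde G(\mathbb R)}(\delta,H)$.*

*Proof.* Put $\xi=\lambda-\rho$. The pairing of $\lambda$ with a compact simple coroot is a positive integer. Together with $(*)$, this shows that $\xi$ is dominant. Every non-compact positive root $\beta$ involves a non-compact simple root, so $(\xi,\beta)>0$. Choose $\epsilon>0$ with $\epsilon\le2(\xi,\beta)$ for all such $\beta$.

Let $\tau$ be a $\tilde K_\infty$-type of highest weight $\xi+\rho_n+\nu$, where $\nu=\rho_n-\sum_{\beta\in C}\beta$. Every constituent of $V$ has this form. The module $\mathbb S$ has a constituent of lowest weight $-\rho_n$. By [PRV67], $\tau\otimes\mathbb S$ therefore contains a type of highest weight $u(\xi+\nu)$, with $u$ in the compact Weyl group.

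The square of the Dirac operator is non-negative on this type. On the $\tau$-isotypic part of $H$, this gives

$$\Omega+|\rho|^2\le|u(\xi+\nu)+\rho_c|^2=|\xi|^2+|u\nu+\rho_c|^2+2(\xi,\nu)+2(u\xi,\rho_c).$$

Now $u\nu+\rho_c$ is $\rho$ minus a sum of distinct positive roots. It is a weight of the representation of highest weight $\rho$, so its norm is at most $|\rho|$. Also $(u\xi,\rho_c)\le(\xi,\rho_c)$. The right side is therefore at most $|\lambda|^2-2\sum_{\beta\in C}(\xi,\beta)$. Hence

$$\Box\ge\epsilon\ \text{ on the $\tau$-isotypic part whenever } C\ne\emptyset. \tag{1}$$

In particular $\Box\ge\epsilon$ on the odd part. The even and odd parts have the same non-zero spectrum, which gives the gap.

Suppose $H$ is irreducible and the kernel is non-zero. Then $\Box$ acts by zero on $H$. By (1), $H$ contains $\tau_\Lambda$ and no type of highest weight $\Lambda-\beta$ with $\beta$ non-compact and positive. These two properties characterize $\delta$. This is due to Schmid [Sch75]; the Lie-algebraic argument of [VZ84, §6] allows any finite center. The statement for general $H$ follows by direct integral decomposition. ∎

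### 2.3. Test Functions

Fix an even Schwartz function $\psi$ on $\mathbb R$ with $\psi(0)=1$ and Fourier transform supported in $[-1,1]$. For a type $\tau$ occurring in $V$, let $\mathrm{pr}_\tau$ be the isotypic projector.

By finite propagation speed [CGT82], for $t\ge1$ there is $a_{\tau,t}\in C_c^\infty(\tilde G(\mathbb R))$ that acts as $\psi(t\sqrt\Box)\,\mathrm{pr}_\tau$ in every genuine unitary representation. It is invariant under conjugation by $K_\infty$, and it is supported within distance $t$ of $\tilde K_\infty$. Define

$$h_t=\sum_\tau\frac{[V^+:\tau]-[V^-:\tau]}{\dim\tau}\,a_{\tau,t}.$$

These functions are very cuspidal in the sense of Labesse, who observed this property of Dirac indices in [Lab91].

**Lemma 2.3.1.** *Let $P=MN$ be a proper real parabolic subgroup. Then $\int_{N(\mathbb R)}h_t(xn)\,dn=0$ for all $x\in\tilde P(\mathbb R)$.*

*Proof.* Take $M$ stable under the Cartan involution, and let $\chi$ be the character of $V^+-V^-$. The squared absolute value of the graded character of $\mathbb S$ at $l$ is $\det(1-\mathrm{Ad}(l)\mid\mathfrak p)$. Elements of $K_\infty\cap M$ fix a non-zero vector in $\mathfrak p$, so $\chi$ vanishes on their preimages.

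Let $\eta$ be an irreducible genuine unitary representation of $\tilde M(\mathbb R)$. The operator $\Box$ is scalar on $\mathrm{Ind}_P^G\eta$. So $h_t$ acts there as a multiple of convolution with $\bar\chi$ over $K_\infty$.

Compare the integral kernels of these two operators at $(1,1)$ in the compact picture. The first is $\eta(h_{t,P})$, where $h_{t,P}$ is the normalized constant term. The second is $\int_{K_\infty\cap M}\bar\chi(l)\eta(l)\,dl=0$. Thus $\eta(h_{t,P})=0$ for all $\eta$, and $h_{t,P}=0$. ∎

**Lemma 2.3.2.** *As $t\to\infty$, the functions $h_t$ converge in Harish-Chandra's Schwartz space. The limit $h_\infty$ is a sum of $\tilde K_\infty$-finite matrix coefficients of $\delta^\vee$, and $\operatorname{tr}\delta(h_\infty)=1$.*

*Proof.* The Schwartz topology is defined by the $L^2$-norms of two-sided derivatives, weighted by powers of the distance to $\tilde K_\infty$ [Var77]. On functions with fixed left and right $\tilde K_\infty$-types, the $L^2$-norms of derivatives are controlled by powers of $\Box$.

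Let $t\le s\le2t$. For all $m$ and $N$,

$$\sup_{x\in\{0\}\cup[\epsilon,\infty)}(1+x)^m\,|\psi(t\sqrt x)-\psi(s\sqrt x)|=O(t^{-N}).$$

Apply proposition 2.2.1 to the genuine regular representation. By Sobolev's inequality, every derivative of $h_t-h_s$ has $L^2$-norm $O(t^{-N})$. The support has radius at most $2t$, so the weights cost only a fixed power of $t$. Summing dyadically gives convergence.

The limit acts in the regular representation as $(\dim\tau_\Lambda)^{-1}$ times the projector onto the $\tau_\Lambda$-part of the $\delta$-isotypic subspace. This gives the remaining claims. ∎

For a Levi subgroup $M$, let $v_M(x)$ be the volume of the convex hull of the points $-H_P(x)$, where $P$ runs over the parabolics with Levi factor $M$. We use the main result of [Art76], which is a theorem about reductive Lie groups, for the group $\tilde G(\mathbb R)$.

**Theorem 2.3.3** (Arthur). *Let $\gamma\in\tilde G(\mathbb R)$ be regular semisimple. Let $A$ be the maximal $\mathbb R$-split subtorus of the centralizer of its image, and let $M$ be the centralizer of $A$. Then*

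$$J(\gamma,h)=\int_{A(\mathbb R)^0\backslash G(\mathbb R)}h(x^{-1}\gamma x)\,v_M(x)\,dx$$

*is a tempered distribution in $h$, and $J(\gamma,h_\infty)=(-1)^{\dim A}\,\Theta_\delta(\gamma^{-1})$.*

Here the same measure on $A(\mathbb R)^0\cong\mathfrak a_M$ is used for the quotient and for $v_M$.

## 3. Trace Formula

We use the notation $H_P$, $\hat\tau_P$, $F^P$, $\sigma_1^2$ of [Art78]. All of it refers to the linear group. Fix a point $\mathcal T$ deep in the positive chamber. For a genuine $f\in C_c^\infty(\tilde G(\mathbb A_f))$, put $\varphi_t=h_t\otimes f$ and

$$I(t)=\int_{G(\mathbb Q)\backslash G(\mathbb A)}F^G(x,t\mathcal T)\sum_{\gamma\in G(\mathbb Q)}\varphi_t(x^{-1}\gamma x)\,dx.$$

Here $F^G(\cdot,t\mathcal T)$ is the indicator function of the image of a Siegel set truncated at height $t\mathcal T$.

### 3.1. Spectral Side

**Proposition 3.1.1.** *We have $\lim_{t\to\infty}I(t)=\operatorname{tr}(f\mid\mathcal S_\delta)$.*

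*Proof.* Let $f$ be bi-invariant under a small compact open subgroup $U$. Let $H$ be the space of genuine $U$-invariant vectors in $L^2(G(\mathbb Q)\backslash\tilde G(\mathbb A))$. View $\mathrm{Hom}_{\tilde K_\infty}(V,H)$ as a space of sections of a graded bundle, and let $\mathbf 1_t$ be multiplication by $F^G(\cdot,t\mathcal T)$. Then

$$I(t)=\operatorname{str}\big(\mathbf 1_t\,R(f)\,\psi(t\sqrt\Box)\,\mathbf 1_t\big).$$

Let $\Pi$ be the projector onto $\ker\Box=\mathcal S_\delta^U$. It has finite rank, so $\operatorname{str}(\mathbf 1_tR(f)\Pi\mathbf 1_t)$ tends to the desired trace. By proposition 2.2.1, for any fixed $m$,

$$\psi(t\sqrt\Box)-\Pi=(1+\Box)^{-m}C_t(1+\Box)^{-m},\qquad\|C_t\|=O(t^{-N})\ \text{ for all }N.$$

The operator $R(f)$ is bounded and commutes with $\Box$. It therefore suffices to show that, for large $m$, the Hilbert–Schmidt norm of $\mathbf 1_t(1+\Box)^{-m}$ grows at most polynomially in $t$.

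Let $D$ be a compact symmetric neighborhood of $1$ in $G(\mathbb A)$, and put $n(x)=\#\{\gamma\in G(\mathbb Q):\gamma x\in xD^2\}$. Sobolev's inequality on $xD$ gives $|s(x)|^2\ll n(x)\|(1+\Box)^ms\|^2$ for every section $s$. So the squared Hilbert–Schmidt norm is $\ll\int F^G(x,t\mathcal T)\,n(x)\,dx$.

For $x\in yD$ we have $n(x)\le\#\{\gamma:\gamma x\in yD^3\}$. The integral of $n$ over the image of $yD$ is thus at most $\operatorname{vol}(D^3)$. Finally, the truncated Siegel set is covered by $O(t^{\operatorname{rank}_{\mathbb Q}G})$ sets of the form $yD$. ∎

### 3.2. Geometric Side

For regular semisimple $\gamma\in G(\mathbb Q)$, the centralizer $T_\gamma$ is a torus. Let $A_\gamma$ be its maximal $\mathbb Q$-split subtorus. Write the canonical lift of $\gamma$ as $\gamma_\infty\gamma_f$; the two factors are defined up to a common sign.

**Definition.** Call $\gamma$ *relevant* if $A_\gamma$ is also the maximal $\mathbb R$-split subtorus of $T_\gamma$, and $\gamma$ is central in $\tilde T_\gamma(\mathbb A)$. For relevant $\gamma$, put

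$$c_\gamma=\operatorname{vol}(T_\gamma(\mathbb Q)\backslash T_\gamma(\mathbb A_f)),\qquad O(\gamma_f,f)=\int_{T_\gamma(\mathbb A_f)\backslash G(\mathbb A_f)}f(x^{-1}\gamma_fx)\,dx.$$

The first condition makes $T_\gamma(\mathbb Q)$ discrete and cocompact in $T_\gamma(\mathbb A_f)$, so $c_\gamma\in\mathbb Q$. The second makes the orbital integral well defined. It is rational when $f$ is $\mathbb Q$-valued.

We say that $f$ has *regular support* if, at some prime, its support consists of regular semisimple elements.

**Proposition 3.2.1.** *Let $f$ have regular support, and take $\mathcal T$ deep enough in terms of $f$. Then for all $t\ge1$,*

$$I(t)=\sum_\gamma c_\gamma\,J(\gamma_\infty,h_t)\,O(\gamma_f,f),$$

*summed over the relevant conjugacy classes in $G(\mathbb Q)$. Only finitely many of these have $O(\gamma_f,f)\ne0$.*

*Proof. Step 1: truncation.* For a standard parabolic $P$, put $K_P(x)=\sum_{\gamma\in P(\mathbb Q)}\varphi_t(x^{-1}\gamma x)$. We claim that

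$$F^G(x,t\mathcal T)K_G(x)=\sum_P(-1)^{\dim A_P}\sum_{\xi\in P(\mathbb Q)\backslash G(\mathbb Q)}K_P(\xi x)\,\hat\tau_P(H_P(\xi x)-t\mathcal T). \tag{2}$$

By the partition in [Art78, §§6–7], the right side equals

$$\sum_{P_1\subseteq P_2}\ \sum_{\xi\in P_1(\mathbb Q)\backslash G(\mathbb Q)}F^{P_1}(\xi x,t\mathcal T)\,\sigma_1^2(H_0(\xi x)-t\mathcal T)\sum_{P_1\subseteq P\subseteq P_2}(-1)^{\dim A_P}K_P(\xi x).$$

Suppose $F^{P_1}\sigma_1^2$ is non-zero at $x$. After a translation by $P_1(\mathbb Q)$, the point $x$ lies in a Siegel set relative to $P_2$. Moreover $\alpha(H_0(x))>t\alpha(\mathcal T)$ for each simple root $\alpha$ that occurs in the Levi factor of $P_2$ but not in that of $P_1$.

If $\gamma\in P_2(\mathbb Q)\setminus P_1(\mathbb Q)$, the Bruhat decomposition gives one such $\alpha$ whose fundamental weight satisfies

$$\varpi_\alpha(H_0(\gamma x))\le\varpi_\alpha(H_0(x))-c\,\alpha(H_0(x))+c',$$

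with $c>0$ and $c'$ depending only on $G$. On the other hand, $\varphi_t(x^{-1}\gamma x)\ne0$ forces $H_0(\gamma x)-H_0(x)=O(t)$. For deep $\mathcal T$, these are incompatible for every $t\ge1$.

So $K_P(x)=K_{P_1}(x)$ in the inner sum, which then vanishes unless $P_1=P_2$. Since $\sigma_1^1=0$ unless $P_1=G$, we obtain (2).

*Step 2: unfolding.* Only regular semisimple classes contribute. Fix one, with representative $\gamma$ chosen so that the centralizer $M$ of $A_\gamma$ is semistandard. The rational parabolics containing $\gamma$ are exactly those containing $M$.

As in [Art78, §8], the alternating sum of the $\hat\tau_P$ over these parabolics is the indicator function of a convex hull in $\mathfrak a_M$. Its vertices are the points $-H_P(x)$, each shifted by a vector that depends only on $P$ and $t\mathcal T$. Let $v_M(x,t\mathcal T)$ be its volume.

Left translation of $x$ by $T_\gamma(\mathbb A)$ multiplies $\varphi_t(x^{-1}\gamma x)$ by the commutator character of $\gamma$. This character is trivial on $T_\gamma(\mathbb Q)A_\gamma(\mathbb R)^0$. The class therefore contributes zero unless $\gamma$ is central in $\tilde T_\gamma(\mathbb A)$. In that case it contributes

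$$\operatorname{vol}\big(T_\gamma(\mathbb Q)A_\gamma(\mathbb R)^0\backslash T_\gamma(\mathbb A)\big)\int_{T_\gamma(\mathbb A)\backslash G(\mathbb A)}\varphi_t(x^{-1}\gamma x)\,v_M(x,t\mathcal T)\,dx. \tag{3}$$

*Step 3: the weight.* Let $P\supseteq T_\gamma$ be a proper real parabolic with unipotent radical $N$. Let $u$ be a continuous function on $T_\gamma(\mathbb R)N(\mathbb R)\backslash G(\mathbb R)/K_\infty$. The Iwasawa decomposition, the usual change of variables on $N$, and lemma 2.3.1 give

$$\int_{T_\gamma(\mathbb R)\backslash G(\mathbb R)}h_t(x^{-1}\gamma_\infty x)\,u(x)\,dx=0. \tag{4}$$

The product formula for $(G,M)$-families [Art81, lem. 6.3] gives

$$v_M(x,t\mathcal T)=v_M(x_\infty)+\sum_{M\subseteq P\ne G}v_M^P(x_\infty)\,d_P(x_f,t\mathcal T)$$

for certain functions $d_P$. Each $v_M^P$ is left invariant under the unipotent radical of $P$. By (4), only $v_M(x_\infty)$ survives.

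Suppose that $T_\gamma$ has a larger $\mathbb R$-split subtorus, with centralizer $M_1$. Then $v_M(x_\infty)$ is the volume of a projection of the convex hull for $M_1$ to a space of smaller dimension. By descent [Art88, prop. 7.1], it is a fixed linear combination of the volumes $v_{M_1}^P(x_\infty)$ of proper faces. So (3) vanishes, again by (4).

Hence only relevant classes remain. For these, $A_\gamma(\mathbb R)^0\backslash T_\gamma(\mathbb R)$ is compact, and (3) is the stated term.

*Step 4: finiteness.* Let $\gamma$ be relevant with $O(\gamma_f,f)\neq0$. There are finitely many choices of $M$. For each rational character of $M$, the product formula bounds its archimedean absolute value at $\gamma$ in terms of the support of $f$. Since $A_\gamma(\mathbb R)^0\backslash T_\gamma(\mathbb R)$ is compact, the eigenvalues of $\gamma_\infty$ are bounded.

So the adelic class of $\gamma$ meets a fixed compact set. Only finitely many rational semisimple classes do so [Kot86, prop. 8.2]. ∎

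### 3.3. Final Formula

**Theorem 3.3.1.** *If $f$ has regular support, then*

$$\operatorname{tr}(f\mid\mathcal S_\delta)=\sum_\gamma(-1)^{\dim A_\gamma}\,c_\gamma\,\Theta_\delta(\gamma_\infty^{-1})\,O(\gamma_f,f),$$

*where the sum runs over the relevant classes and is finite.*

*Proof.* Let $t\to\infty$ in proposition 3.2.1. Use proposition 3.1.1 on the left, and lemma 2.3.2 and theorem 2.3.3 on the right. ∎

*Note.* For $\mathbb Q$-valued $f$, each term is algebraic by theorem 2.1.2. A general element of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ permutes the eigenvalues of $\gamma$ and changes the square roots, in a way that depends on $\gamma$. We will control this by making every $T_\gamma$ split at one prime.

## 4. Computations at a Split Prime

### 4.1. Set-up

Let $r\equiv1\pmod4$ be a prime at which $G$ splits. Fix a split model over $\mathbb Z_r$, a Borel subgroup $TN$, and the corresponding Iwahori subgroup $I\subseteq K=G(\mathbb Z_r)$. The cover $\tilde G_r$ of $G(\mathbb Q_r)$ splits uniquely over $K$. Let $e$ be the genuine idempotent that projects onto $K$-fixed vectors.

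By [BD01, prop. 4.13], for $y\in Y_{\mathrm{ad}}$, $a\in\mathbb Q_r^\times$ and $\tilde t$ over $t\in T(\mathbb Q_r)$,

$$\mathrm{Ad}(y(a))\,\tilde t=(a,b_y(t))_r\;\tilde t, \tag{5}$$

where $(\cdot,\cdot)_r$ is the Hilbert symbol. Define

$$Y^+=\{y\in Y_{\mathrm{ad}}:b_y\in2X\},\qquad Y_2=Y\cap Y^+.$$

Put $n_\alpha=2/\gcd(2,Q(\alpha^\vee))$. Then $y\in Y^+$ exactly when $\langle\alpha,y\rangle\in n_\alpha\mathbb Z$ for all roots $\alpha$. In other words, $Y^+$ is the weight lattice of the root system $\{n_\alpha\alpha^\vee\}$.

For $h\in Y^+$, we write $\pi^h$ and $e^h$ for the conjugates by $h(r)$. This defines an action of the finite group $Y^+/Y_2$ on isomorphism classes of representations.

Since $(r,r)_r=1$, the canonical lifts of the elements $\alpha^\vee(r)$, for simple $\alpha$, define a $W$-equivariant homomorphism $y\mapsto\tilde y$ from $Y$ to $\tilde T(\mathbb Q_r)$. For $y\in Y_2$, the element $\tilde y$ is central in $\tilde T(\mathbb Q_r)$. So if $\pi$ is irreducible and genuine, $Y_2$ acts on the finite-dimensional space

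$$\mathcal J(\pi)=(\pi_N)^{T(\mathbb Z_r)},$$

where $\pi_N$ is the unnormalized Jacquet module.

For strictly dominant $y\in Y_2$, let $u_y$ be the $\mathbb Q$-valued genuine function that acts as $\pi(e_I)\pi(\tilde y)\pi(e_I)$. Here $e_I$ projects onto $I$-fixed vectors. We recall three consequences of the Iwahori factorization [Cas95], whose proofs are unchanged on the cover.

- Every element of $Iy(r)I$ is conjugate to an element of $y(r)T(\mathbb Z_r)$. In particular it is regular semisimple with split centralizer.
- The map $\pi^I\to\mathcal J(\pi)$ is surjective.
- We have $\operatorname{tr}\pi(u_y)=\operatorname{tr}(\tilde y\mid\mathcal J(\pi))$.

### 4.2. Detecting Spherical Representations

A character $\chi$ of $Y_2$ determines an irreducible unramified genuine representation of $\tilde T(\mathbb Q_r)$, and so a normalized principal series $\mathrm{Ind}(\chi)$. This has exactly one $K$-spherical constituent, which depends only on the $W$-orbit of $\chi$. Every irreducible genuine spherical representation arises in this way [McN12, GG18].

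**Lemma 4.2.1.** *Let $\pi_0$ be irreducible, genuine and $K$-spherical. The modules $\mathcal J(\pi_0^h)$, for $h\in Y^+$, are all isomorphic. There is a character of $Y_2$ that occurs in them and in no $\mathcal J(\pi)$ with $\pi$ irreducible and outside the orbit of $\pi_0$.*

*Proof.* By (5), $h(r)$ acts trivially on $\tilde T(\mathbb Q_r)$. It also normalizes $N$. This proves the first claim, and shows that $\mathrm{Ind}(\chi)^h\cong\mathrm{Ind}(\chi)$.

Let $\pi_0^\vee$ be the spherical constituent of $\mathrm{Ind}(\chi)$, and extend $\chi$ to $Y^+$. Let $T^+$ be the split torus with cocharacter lattice $Y^+$, acting on $G$ through the adjoint torus. The reductive group $G\rtimes T^+$ has the Brylinski–Deligne cover $\tilde G_r\rtimes T^+(\mathbb Q_r)$, and its analog of $Y_2$ is $Y_2\oplus Y^+$.

The sum map $Y_2\oplus Y^+\to Y^+$ is $W$-equivariant and surjective, and its kernel consists of central cocharacters. Pull $\chi$ back along this map. The resulting principal series of the larger group restricts to $\mathrm{Ind}(\chi)$, and has the same Iwahori-fixed vectors.

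Now apply the Bernstein presentation of the genuine Iwahori–Hecke algebra [Sav04, GGK22] to the larger group. It makes $\mathrm{Ind}(\chi)^I$ a principal series module for the affine Hecke algebra with equal parameters $r$, roots $n_\alpha\alpha^\vee$ and lattice $Y^+$.

Kato's theorem [Kat82, thm. 2.4] says that such a module is generated by its spherical vector under two conditions. The stabilizer of the parameter must be generated by the reflections in the roots on which it is trivial, and the numerator of the $c$-function must be non-zero. The first condition is automatic because $Y^+$ is the weight lattice. The second holds when the absolute value of the parameter lies in a suitable closed chamber. So after replacing $\chi$ by a $W$-conjugate, the spherical vector $v$ generates.

It follows that $\mathrm{Ind}(\chi)^I$ lies in the $\tilde G_r$-span of the vectors $h(r)v$, for $h\in Y^+$. Any irreducible quotient of $\mathrm{Ind}(\chi)$ with an $I$-fixed vector therefore has a $K$-spherical conjugate under $Y^+$. That conjugate is again a constituent of $\mathrm{Ind}(\chi)$, so it is $\pi_0^\vee$.

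Let $\chi'$ be $\chi^{-1}$ times the square root of the modulus character. By Frobenius reciprocity, $\chi'$ occurs in $\mathcal J(\pi)$ exactly when $\pi$ embeds in $\mathrm{Ind}(\chi^{-1})$. In that case $\pi^\vee$ is a quotient of $\mathrm{Ind}(\chi)$ with an $I$-fixed vector, so $\pi$ lies in the orbit of $\pi_0$. At least one irreducible $\pi$ embeds. By the first claim, $\chi'$ then occurs for every member of the orbit. ∎

**Proposition 4.2.2.** *Let $\Delta$ be a finite $\mathbb C$-linear combination of irreducible genuine representations of $\tilde G_r$. Suppose $\operatorname{tr}\Delta(u_y)=0$ for all strictly dominant $y\in Y_2$. Then*

$$\sum_{h\in Y^+/Y_2}\operatorname{tr}\Delta(e^h)=0.$$

*Proof.* Distinct characters of $Y_2$ stay linearly independent on the semigroup of strictly dominant elements. So each character has total multiplicity zero in $\mathcal J(\Delta)$. By lemma 4.2.1, the coefficients of $\Delta$ sum to zero over the orbit of each spherical representation. The function $\pi\mapsto\sum_h\operatorname{tr}\pi(e^h)$ is constant on these orbits and zero elsewhere. ∎

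## 5. Rationality

### 5.1. Set-up

Let $m$ be the exponent of $Z$. Let $\Sigma$ be a finite set of primes containing those that divide $6m$. Take it large enough that $G$ has a reductive model over $\mathbb Z[1/\Sigma]$ and the cover splits over $K^\Sigma=\prod_{p\notin\Sigma}G(\mathbb Z_p)$. This splitting is unique, and $k$ is unramified outside $\Sigma$.

Let $\mathcal H_\Sigma$ be the space of $\mathbb Q$-valued genuine functions in $C_c^\infty(\tilde G(\mathbb A_f))$ that are bi-invariant under $K^\Sigma$ and invariant under conjugation by $G_{\mathrm{ad}}(\mathbb Z_p)$ for all $p\notin\Sigma$. Every $\mathbb Q$-valued genuine test function lies in $\mathcal H_\Sigma$ once $\Sigma$ is large enough.

Choose an integer $\mathfrak n$ supported on $\Sigma$ such that, at each place of $k$ above $\Sigma$, the elements congruent to $1$ modulo $\mathfrak n$ are $m$-th powers. Let $k_\Sigma$ be the compositum of $k(i)$ and the narrow ray class field of $k$ modulo $\mathfrak n$. If $Z=1$, take $k_\Sigma=k(i)$ instead.

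The field $k_\Sigma$ is Galois over $\mathbb Q$ and abelian over $k$. Call a prime $r\notin\Sigma$ *auxiliary* if it splits completely in $k_\Sigma$. Section 4 applies at every auxiliary prime.

### 5.2. Two Symmetries

**Lemma 5.2.1.** *Let $r$ be auxiliary and let $f=f^r\otimes e\in\mathcal H_\Sigma$. For all $g\in G_{\mathrm{ad}}(\mathbb Q_r)$,*

$$\operatorname{tr}(f^r\otimes e^g\mid\mathcal S_\delta)=\operatorname{tr}(f\mid\mathcal S_\delta).$$

*Proof.* This is clear if $Z=1$. In general, at each place $v$ the quotient of $G_{\mathrm{ad}}(\mathbb Q_v)$ by the image of $G(\mathbb Q_v)$ embeds in $H^1(\mathbb Q_v,Z)$. For $p\notin\Sigma$, Lang's theorem shows that $G_{\mathrm{ad}}(\mathbb Z_p)$ maps onto the unramified classes. At $r$, the quotient by the unramified classes is $\mathrm{Hom}(\mu_m,Z)$. Let $\nu$ be the image of $g$ in this group.

Choose a prime $\mathfrak r$ of $k$ above $r$. Since $G$ is inner over $k$, the homomorphism $\nu$ is defined over $k\subseteq k_{\mathfrak r}=\mathbb Q_r$. Since $r$ is auxiliary, $\mathfrak r$ has a totally positive generator $\varpi\equiv1\pmod{\mathfrak n}$. Let $[\varpi]\in H^1(k,\mu_m)$ be its Kummer class, and put

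$$c=\mathrm{cores}_{k/\mathbb Q}\,\nu_*[\varpi]\in H^1(\mathbb Q,Z).$$

This class is trivial at infinity and on $\Sigma$. It is unramified away from $r$, and has image $\nu$ at $r$. By the Hasse principle for simply connected groups [PR94, thm. 6.6], its image in $H^1(\mathbb Q,G)$ is trivial. So it comes from some $a\in G_{\mathrm{ad}}(\mathbb Q)$.

Conjugation by $a$ preserves $L^2(G(\mathbb Q)\backslash\tilde G(\mathbb A))$ and is inner at infinity. Hence $f$ and $f^a$ have the same trace on $\mathcal S_\delta$. By the local properties of $c$, the function $f^a$ is conjugate under $G(\mathbb A_f)$ to $f^r\otimes e^g$. ∎

**Lemma 5.2.2.** *Let $r$ be auxiliary. Let $\sigma\in\mathrm{Aut}(\mathbb C)$ restrict on $\overline{\mathbb Q}$ to an element of a decomposition group at $r$. There is $g\in G_{\mathrm{ad}}(\mathbb Q_r)$ such that*

$$\sigma\big(\operatorname{tr}(f^r\otimes u_y\mid\mathcal S_\delta)\big)=\operatorname{tr}(f^r\otimes u_y^g\mid\mathcal S_\delta)$$

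*for all $\mathbb Q$-valued $f^r$ and all strictly dominant $y\in Y_2$.*

*Proof.* Let $\iota:\overline{\mathbb Q}\to\overline{\mathbb Q}_r$ define the decomposition group. There is $a\in\mathbb Q_r^\times$ such that

$$\sigma(z)=(a,\iota(z)^2)_r\,z\qquad\text{whenever }\iota(z)^2\in\mathbb Q_r^\times. \tag{6}$$

Use $\iota$ to identify the root datum at infinity with that of the split torus $T$ at $r$. This identification preserves $Q$ and is canonical up to $W$. Take $\mu$ from lemma 2.1.1 and put $g=\mu(a)$.

Expand both traces by theorem 3.3.1. A relevant $\gamma$ that contributes to either one is conjugate in $G(\mathbb Q_r)$ to some $t\in T(\mathbb Q_r)$. The lifts of $t$ are central in $\tilde T(\mathbb Q_r)$. By (5), $b_{y'}(t)$ is therefore a square for every $y'\in Y$. Since $w\mu-\mu\in Y$, lemma 2.1.1 gives

$$(2w\lambda-2\rho)(t)\in b_\mu(t)\cdot(\mathbb Q_r^\times)^2\qquad\text{for all }w\in W.$$

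The values of the roots at $\gamma$ map into $\mathbb Q_r$, so $\sigma$ fixes them. By (6), $\sigma$ multiplies all the square roots in theorem 2.1.2 by the same sign. Thus

$$\sigma\big(\Theta_\delta(\gamma_\infty^{-1})\big)=(a,b_\mu(t))_r\,\Theta_\delta(\gamma_\infty^{-1}).$$

The other factors in the term of $\gamma$ are rational.

On the other side, $\mathrm{Ad}(g)$ preserves the invariant measure on $T(\mathbb Q_r)\backslash G(\mathbb Q_r)$. So the orbital integral of $u_y^g$ at $\tilde t$ is that of $u_y$ at $\mathrm{Ad}(g)\tilde t$. By (5), this is $(a,b_\mu(t))_r$ times the orbital integral of $u_y$ at $\tilde t$. The two sides therefore agree term by term. ∎

### 5.3. The Main Theorem

**Theorem 5.3.1.** *Let $\delta$ be a genuine discrete series representation satisfying $(*)$. Then*

$$\operatorname{tr}(f\mid\mathcal S_\delta)\in k_\Sigma\qquad\text{for all }f\in\mathcal H_\Sigma.$$

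*In particular, every $\mathbb Q$-valued genuine test function has trace in $k^{\mathrm{ab}}$. If $Z=1$, every such function has trace in $k$.*

*Proof.* Put $\theta=\operatorname{tr}(f\mid\mathcal S_\delta)$. For all but finitely many auxiliary primes $r$, we can write $f=f^r\otimes e$. Fix such an $r$, and take $\sigma$ and $g$ as in lemma 5.2.2.

For an irreducible representation $\pi$ of $\tilde G_r$ with $\pi^I\ne0$, let $m(\pi)$ be the trace of $f^r$ on $\mathrm{Hom}_{\tilde G_r}(\pi,\mathcal S_\delta)$. Define $m_g(\pi)$ in the same way using $\mathcal S_\delta^g$. By admissibility, both are finitely supported. Put

$$\Delta=\sum_\pi\sigma(m(\pi))\,[{}^\sigma\pi]-\sum_\pi m_g(\pi)\,[\pi].$$

Let $\phi$ be one of the functions $u_y$ or $e^h$. It is $\mathbb Q$-valued, and it kills every irreducible representation without $I$-fixed vectors. For $e^h$, this holds because the conjugates of a spherical representation have $\mathcal J\ne0$, by lemma 4.2.1. Consequently

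$$\operatorname{tr}\Delta(\phi)=\sigma\big(\operatorname{tr}(f^r\otimes\phi\mid\mathcal S_\delta)\big)-\operatorname{tr}(f^r\otimes\phi^g\mid\mathcal S_\delta).$$

For $\phi=u_y$, this is zero by lemma 5.2.2. For $\phi=e^h$, it equals $\sigma(\theta)-\theta$ by lemma 5.2.1. Proposition 4.2.2 now gives $\sigma(\theta)=\theta$.

Taking all $\sigma$ that are trivial on $\overline{\mathbb Q}$ shows that $\theta$ is algebraic. Taking all decomposition groups at $r$ shows that $r$ splits completely in $\mathbb Q(\theta)$. This holds for almost every prime that splits completely in $k_\Sigma$, so $\theta\in k_\Sigma$ by Chebotarev's theorem.

Finally, suppose $Z=1$, so that $\theta\in k(i)$. The simple factors of $G$ have type $G_2$, $F_4$ or $E_8$. Since $G(\mathbb R)$ has a compact Cartan subgroup, it has no complex factor, and so $k$ is totally real. For every real form of these types, the compact Weyl group contains $-1$. Hence $\delta$ is isomorphic to its complex conjugate, and so is $\mathcal S_\delta$. Thus $\theta$ is real and lies in $k$. ∎

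## 6. Consequences

### 6.1. Eigenvalues and Conjugates

For $p\notin\Sigma$, call a genuine spherical function at $p$ *standard* if it is supported over a single double coset of $G(\mathbb Z_p)$ and takes the values $\pm1$ there.

**Corollary 6.1.1.** *Let $\delta$ satisfy $(*)$. Let $\delta\otimes\pi_f$ occur in the discrete spectrum of $\tilde G(\mathbb A)$, with $\pi_f$ unramified outside $\Sigma$.*

1. *For every $\sigma\in\mathrm{Aut}(\mathbb C/k^{\mathrm{ab}})$, the representation $\delta\otimes{}^\sigma\pi_f$ occurs with the same multiplicity.*
2. *The representation $\pi_f$ has a model over a finite extension of $k^{\mathrm{ab}}$.*
3. *One number field contains the squares of the eigenvalues on $\pi_f$ of all standard functions at all $p\notin\Sigma$.*

*If $Z=1$, then (1) and (2) hold with $k$ in place of $k^{\mathrm{ab}}$. In that case the eigenvalues themselves lie in one number field.*

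*Proof.* By theorem 5.3.1, the semisimple admissible representations $\mathcal S_\delta$ and ${}^\sigma\mathcal S_\delta$ have the same character. They are therefore isomorphic, which is (1).

Choose $U=U_\Sigma K^\Sigma$ with $\pi_f^U\ne0$. The image of the complex Hecke algebra in $\mathrm{End}(\mathcal S_\delta^U)$ is semisimple, so its trace form is non-degenerate. That form takes values in $k^{\mathrm{ab}}$ on the $k^{\mathrm{ab}}$-valued functions. Their image is therefore a $k^{\mathrm{ab}}$-form of the algebra. This form splits over a finite extension. The simple module $\pi_f^U$, and hence $\pi_f$, is defined over that extension. This proves (2).

Let $\phi$ be standard at $p$. The group $G_{\mathrm{ad}}(\mathbb Z_p)$ is generated by the image of $G(\mathbb Z_p)$ and the integral points of a maximally split maximal torus. So it preserves each double coset, and it sends $\phi$ to $\pm\phi$. Thus it fixes $\phi*\phi$.

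By theorem 5.3.1, the commutative $\mathbb Q$-algebra generated by all these squares acts on $\mathcal S_\delta^U$ with traces in $k_\Sigma$. Its finitely many eigencharacters are permuted by $\mathrm{Aut}(\mathbb C/k_\Sigma)$. Each therefore takes values in a number field, which proves (3).

When $Z=1$, the same arguments apply over $k$. ∎

*Note.* The squares in (3) are needed in general. On $\mathrm{Mp}_2$, the eigenvalue of the first standard function is a rational multiple of $a_p\sqrt{\pm p}$, where $a_p$ is the eigenvalue of the Shimura lift.

### 6.2. Half-Integral Weight on Exceptional Groups

Let $G$ be absolutely simple of type $G_2$, $F_4$ or $E_8$, with $G(\mathbb R)$ the quaternionic real form, and take the metaplectic double cover. The symmetric space has dimension $4d$, where $d=2$, $7$ or $28$ respectively.

The maximal compact subgroup of $\tilde G(\mathbb R)$ has the form $\mathrm{SU}_2\times L$. Let $\delta_w$ be the quaternionic discrete series with lowest type $\mathrm{Sym}^{2w}\boxtimes\mathbf 1$ [GW96]. It exists for $w>d-1$, and it is genuine when $w\in\frac12+\mathbb Z$. The vectors of $\mathcal S_{\delta_w}$ are square-integrable modular forms of weight $w$ in the sense of [LP22].

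**Corollary 6.2.1.** *Let $w\in\frac12+\mathbb Z$ with $w>d$. At every level, all $\mathbb Q$-valued Hecke operators on $\mathcal S_{\delta_w}$ have rational trace. The eigenvalues of each eigenform generate a number field, and every Galois conjugate of its system of eigenvalues occurs in the same weight and level.*

*Proof.* Let $\beta$ be the highest root in the chamber of $\delta_w$. The non-compact positive roots are those that pair to $1$ with $\beta^\vee$. We have $\Lambda=w\beta$ and $2\rho_n=d\beta$, so $\lambda=\rho+(w-d)\beta$. Thus $(*)$ holds exactly when $w>d$. Here $Z=1$ and $k=\mathbb Q$, so theorem 5.3.1 and corollary 6.1.1 apply. ∎

This covers every half-integral weight in the discrete series range except the lowest one, $w=d-\frac12$. On $G_2$, it covers all half-integral $w\ge\frac52$.

## References

- [Art76] J. Arthur, *The characters of discrete series as orbital integrals*, Invent. Math. 32 (1976).
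- [Art78] J. Arthur, *A trace formula for reductive groups I*, Duke Math. J. 45 (1978).
- [Art81] J. Arthur, *The trace formula in invariant form*, Ann. of Math. 114 (1981).
- [Art88] J. Arthur, *The invariant trace formula I: Local theory*, J. Amer. Math. Soc. 1 (1988).
- [Art89] J. Arthur, *The $L^2$-Lefschetz numbers of Hecke operators*, Invent. Math. 97 (1989).
- [BD01] J.-L. Brylinski and P. Deligne, *Central extensions of reductive groups by $\mathbf K_2$*, Publ. Math. IHÉS 94 (2001).
- [BHR94] D. Blasius, M. Harris and D. Ramakrishnan, *Coherent cohomology, limits of discrete series, and Galois conjugation*, Duke Math. J. 73 (1994).
- [Cas95] W. Casselman, *Introduction to the theory of admissible representations of $p$-adic reductive groups*, notes (1995).
- [CGT82] J. Cheeger, M. Gromov and M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).
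- [Clo90] L. Clozel, *Motifs et formes automorphes*, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press (1990).
- [Dal21] R. Dalal, *Counting discrete, level-1, quaternionic automorphic representations on $G_2$*, arXiv (2021).
- [GG18] W. T. Gan and F. Gao, *The Langlands–Weissman program for Brylinski–Deligne extensions*, Astérisque 398 (2018).
- [GGK22] F. Gao, N. Gurevich and E. Karasiewicz, *Genuine pro-$p$ Iwahori–Hecke algebras, Gelfand–Graev representations, and some applications*, arXiv:2204.13053.
- [GI18] W. T. Gan and A. Ichino, *The Shimura–Waldspurger correspondence for $\mathrm{Mp}_{2n}$*, Ann. of Math. 188 (2018).
- [GW96] B. Gross and N. Wallach, *On quaternionic discrete series representations, and their continuations*, J. Reine Angew. Math. 481 (1996).
- [HC65] Harish-Chandra, *Discrete series for semisimple Lie groups I*, Acta Math. 113 (1965).
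- [Her83] R. Herb, *Discrete series characters and Fourier inversion on semisimple real Lie groups*, Trans. Amer. Math. Soc. 277 (1983).
- [HL12] R. Hill and D. Loeffler, *$p$-adic interpolation of metaplectic forms of cohomological type*, Int. J. Number Theory 8 (2012).
- [HP74] R. Hotta and R. Parthasarathy, *Multiplicity formulae for discrete series*, Invent. Math. 26 (1974).
- [Kat82] S. Kato, *Irreducibility of principal series representations for Hecke algebras of affine type*, J. Fac. Sci. Univ. Tokyo 28 (1982).
- [Kot86] R. Kottwitz, *Stable trace formula: elliptic singular terms*, Math. Ann. 275 (1986).
- [Lab91] J.-P. Labesse, *Pseudo-coefficients très cuspidaux et $K$-théorie*, Math. Ann. 291 (1991).
- [Li14] W.-W. Li, *La formule des traces pour les revêtements de groupes réductifs connexes IV*, Ann. Inst. Fourier 64 (2014).
- [Li24] W.-W. Li, *Arthur packets for metaplectic groups*, arXiv:2410.13606.
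- [LP22] S. Leslie and A. Pollack, *Modular forms of half-integral weight on exceptional groups*, arXiv:2205.15391.
- [McN12] P. McNamara, *Principal series representations of metaplectic groups over local fields*, Progr. Math. 300 (2012).
- [MW95] C. Mœglin and J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge Univ. Press (1995).
- [Par72] R. Parthasarathy, *Dirac operator and the discrete series*, Ann. of Math. 96 (1972).
- [PR94] V. Platonov and A. Rapinchuk, *Algebraic groups and number theory*, Academic Press (1994).
- [PRV67] K. R. Parthasarathy, R. Ranga Rao and V. S. Varadarajan, *Representations of complex semi-simple Lie groups and Lie algebras*, Ann. of Math. 85 (1967).
- [Sav04] G. Savin, *On unramified representations of covering groups*, J. Reine Angew. Math. 566 (2004).
- [Sch75] W. Schmid, *Some properties of square-integrable representations of semisimple Lie groups*, Ann. of Math. 102 (1975).
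- [Shi73] G. Shimura, *On modular forms of half integral weight*, Ann. of Math. 97 (1973).
- [Shi00] G. Shimura, *Arithmeticity in the theory of automorphic forms*, Amer. Math. Soc. (2000).
- [Ste94] M. Stern, *Lefschetz formulae for arithmetic varieties*, Invent. Math. 115 (1994).
- [Var77] V. S. Varadarajan, *Harmonic analysis on real reductive groups*, Lecture Notes in Math. 576 (1977).
- [VZ84] D. Vogan and G. Zuckerman, *Unitary representations with non-zero cohomology*, Compositio Math. 53 (1984).
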